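\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Guess}{\mathit{guess}}
\newcommand{\Test}{\mathit{test}}
\newcommand{\Branch}{\mathit{branch}}
\newcommand{\Split}{\mathit{split}}
\newcommand{\Cost}{\mathit{cost}}
\newcommand{\algbox}[2]{\begin{center}\fbox{\begin{minipage}{0.94\textwidth}
\begin{center}\textbf{#1}\end{center}#2\end{minipage}}\end{center}}

\begin{document}

\title{Finding Multiple-Vertex Dominators\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The dominator tree of a flow graph shows which vertices can be cut off from the start vertex by deleting one other vertex, and it can be built in linear time. We consider the deletion of up to $k$ vertices. We give a Las Vegas algorithm that finds, for all vertices at once, a smallest set whose deletion cuts the vertex off, whenever this set has size at most $k$. Its expected running time on an arbitrary graph with $n$ vertices and $m$ arcs is $2^{O(k^2)}m\log n$. To our knowledge, no subquadratic bound was known for general fixed $k$. A second algorithm finds the exact sizes of these sets in $m^{1+o(1)}$ time for every $k=m^{o(1)}$.
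\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $G=(V,A,s)$ be a \emph{flow graph}: a directed graph with $n$ vertices and $m$ arcs in which there is a path from the start vertex $s$ to each vertex. A set $C\subseteq V-\{s,v\}$ is a \emph{dominator set} of $v$ if it meets every path from $s$ to $v$. Let $\kappa(v)$ be the smallest size of such a set, or $\infty$ if there is none. By Menger's theorem, $\kappa(v)$ is the maximum number of internally disjoint paths from $s$ to $v$, unless $(s,v)$ is an arc. Given $k$ with $1\le k\le m$, we want to compute $\min\{\kappa(v),k+1\}$ for every $v\ne s$, and a minimum dominator set of $v$ if $\kappa(v)\le k$. We allow the input to mark some vertices as \emph{ineligible} for dominator sets. Subdividing the arcs then yields the corresponding problem for arc-disjoint paths.

The case $k=1$ is solved by the dominator tree. Lengauer and Tarjan \cite{LT} computed this tree in near-linear time, and linear-time algorithms followed \cite{AHLT,BGKRTW}. Fraczak, Georgiadis, Miller, and Tarjan \cite{FGMT} obtained linear time with no data structure more elaborate than static tree set union. The time bound for $k=1$ is thus optimal, and what remains to be improved is the size of the dominators that can be handled. Dominators with several vertices were studied by Gupta \cite{Gupta}; the problem above is also known as single-source bounded connectivity.

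For general $k$, a separate flow computation for each vertex takes $O(kmn)$ time. Algebraic methods, which treat all pairs of vertices, take $O(m^\omega)$ time \cite{CLL} or $\widetilde O((kn)^\omega)$ time \cite{AJ}, where $\omega$ is the exponent of matrix multiplication. None of these bounds is subquadratic. Faster methods apply in special cases. For acyclic graphs, Cheung, Lau, and Leung \cite{CLL} compute the values in $k^{O(1)}m$ time, and Abboud et al.\ \cite{Abboud} compute cuts by dynamic programming. Gabow's poset \cite{Gabow} handles the vertices whose connectivity from $s$ is the least in the graph. In the related problem of finding edge-connected components, cuts of two arcs can be handled in linear time \cite{GIK} and cuts of three arcs in $O(m\sqrt n\log n)$ time \cite{GKKPP}.

Recently, Haeupler, Jiang, and Saranurak \cite{HJS} reduced flow problems on general graphs to acyclic graphs in almost-linear time and applied this to single-source cuts, but their reduction preserves flow values only approximately. Anand, Saranurak, and Wang \cite{ASW} combined random sources with important separators to build a small oracle for strong connectivity under $k$ failures. Their construction takes $2^{k^{O(1)}}n^{O(1)}$ time.

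We give two exact algorithms for arbitrary flow graphs. Algorithm OD finds the values and the minimum dominator sets. It never errs, and its expected running time is
\[
2^{O(k^2)}\,m\log n,
\]
which is near-linear for every fixed $k$ (Theorem \ref{thm:OD}). Algorithm LD finds the values, with high probability, in expected time
\[
m\cdot 2^{O\left(\sqrt{\log m\,\log(k\log m)}\right)},
\]
which is almost-linear for every $k=m^{o(1)}$ (Theorem \ref{thm:LD}). If ineligible vertices are allowed, an almost-linear bound for $k=m^\delta$ with any fixed $\delta>0$ would refute the strong exponential time hypothesis (Theorem \ref{thm:lower}).

Four sections follow. Section \ref{sec:outer} describes the dominator sets that lie as close to $s$ as possible. Section \ref{sec:small} develops Algorithm OD, which finds all such sets of size at most $k$ for all vertices. Section \ref{sec:large} develops Algorithm LD. Section \ref{sec:remarks} compares the results with the dominator tree and says what they leave open.

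\section{Outermost Dominator Sets}
\label{sec:outer}

It is easier to delete arcs than vertices, so we first transform the graph. A \emph{bundle} is a set of $k+1$ parallel arcs. Delete all loops and all arcs into $s$. Split each vertex $v$ into $v^-$ and $v^+$, joined by one arc if $v\neq s$ is eligible and by a bundle otherwise. Replace each arc $(u,v)$ by a bundle from $u^+$ to $v^-$. Reduce the degrees by inserting binary trees of bundles, and add a new start vertex with one bundle into $s^-$. A minimal set of at most $k$ arcs that separates the start vertex from $v^-$ contains no arc of a bundle. Such sets therefore correspond to the minimal dominator sets of $v$ of size at most $k$. The new graph has $O(m)$ vertices and $O(km)$ arcs.

From now on $G$ is the transformed graph, and $n$ and $m$ refer to it except in the statements of the main theorems. Every vertex has $O(k)$ incident arcs, and $s$ has $k+1$ outgoing arcs and no incoming ones. We write $\partial X$ for the set of arcs entering a vertex set $X$. The function $|\partial X|$ is submodular. Logarithms are base two unless stated otherwise.

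For a set $C$ of arcs, let $D(C)$ be the set of vertices not reachable from $s$ in $G-C$. We say that $C$ \emph{dominates} these vertices and is a dominator set of each. It dominates an arc $e$ if $e\in C$ or the tail of $e$ is in $D(C)$, and it dominates a set if it dominates each member. Domination is transitive. Let $\lambda(v)\le k+1$ be the smallest size of a dominator set of $v$.

If $C$ is a minimal dominator set of $v$, then each $e\in C$ is the only arc of $C$ on some simple path from $s$ to $v$. The vertices after $e$ on this path, including the head of $e$, are in $D(C)$.

A set $C$ is \emph{outermost} if no set $B\ne C$ with $|B|\le|C|$ dominates $C$. Let $I(v)$ be the family of outermost minimal dominator sets of $v$ of size at most $k$. These are the important separators of Marx \cite{Marx}, pushed toward $s$. The facts in this section are essentially known \cite{Marx,CLiuLu}; we prove them in the form we need.

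\begin{lemma}
\label{lem:outer}
(a) Every subset of an outermost set is outermost. Hence an outermost dominator set of $v$ of size at most $k$ contains a member of $I(v)$.

(b) If $C$ is a minimal dominator set of $v$ with $|C|\le k$, then some $B\in I(v)$ with $|B|\le|C|$ dominates $C$.
\end{lemma}
\begin{proof}
(a) Let $C$ be outermost, let $C'\subseteq C$, and let $B$ dominate $C'$ with $|B|\le|C'|$. Then $B\cup(C-C')$ dominates $C$, so it equals $C$. Thus $B\supseteq C'$, and $B=C'$.

(b) Choose $B$ dominating $C$ with $|B|$ minimum and, subject to this, with $D(B)$ maximal. No arc of $B$ has its tail in $D(B)$, since such an arc could be dropped. Suppose $B'$ dominates $B$ and $|B'|\le|B|$. The choice of $B$ gives $D(B')=D(B)$, so $B'$ can dominate an arc of $B$ only by containing it. Thus $B'=B$, and $B$ is outermost.

Let $B_1\subseteq B$ be a minimal dominator set of $v$. For $e\in C$, take a simple path from $s$ to $v$ that meets $C$ only in $e$, and let $P$ be its part after $e$. The vertices of $P$ are in $D(C)\subseteq D(B)$, so $P$ has no arc of $B$. Any path from $s$ that ends with $e$ can be extended by $P$, so it must meet $B_1$. Thus $B_1$ dominates $C$, which forces $B_1=B$.
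\end{proof}

By (b), if $\lambda(v)\le k$ then a smallest member of $I(v)$ is a minimum dominator set of $v$. It suffices to compute the families $I(v)$.

The next lemma runs the usual branching for important separators with searches that stop as early as possible. Local searches for small cuts appear in \cite{CHILP,FNSYY}, and for undirected important separators in \cite{ALLS}. In the lemma, domination refers to paths that start anywhere in a set $S$ of \emph{sources}.

\begin{lemma}
\label{lem:enum}
Let $H$ be a subgraph of $G$, let $S$ be a set of sources, let $v\notin S$, and let $r\le k$. There is a deterministic algorithm that lists at most $4^r$ sets, among them every outermost minimal dominator set of $v$ in $H$ of size at most $r$. The algorithm learns about $S$ only by membership queries, and it receives $2^{O(k)}$ positive answers. If it queries $M$ distinct vertices, it takes $2^{O(k)}M$ steps, where listing the arcs of $H$ at a vertex is one step.
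\end{lemma}
\begin{proof}
We call $\Branch(\emptyset,\{v\})$, where $\Branch(F,T)$ does the following. Give the arcs of $H-F$ unit capacity and find a maximum flow from $S$ to $T$, giving up if its value $f$ exceeds $r-|F|$. If $f=0$, list $F$. Otherwise let $Y$ be the set of vertices not reachable from $S$ in the residual graph. This is the largest set that contains $T$, avoids $S$, and has $f$ entering arcs in $H-F$. Choose one such arc $e=(x,y)$. Call $\Branch(F\cup\{e\},T)$ and, if $x\notin S$, call $\Branch(F,T\cup\{x\})$.

The first call lowers $f$ by at most one, and the second raises $f$ by the maximality of $Y$. Thus $2(r-|F|)-f$ decreases in both. This quantity is at most $2r$ initially and is positive whenever the procedure branches. Hence there are at most $4^r$ leaves.

Let $C$ be one of the desired sets and let $Z=D(C)$. Consider a call with $F\subseteq C$ and $T\subseteq Z$; the first call is of this kind. Then $f\le|C-F|\le r-|F|$. If $f=0$, then $F=C$ by minimality. Otherwise, computing in $H-F$,
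\[
|\partial(Y\cup Z)|\le|\partial Z|+|\partial Y|-|\partial(Y\cap Z)|\le|\partial Z|\le|C-F|.
\]
The set $B=F\cup\partial(Y\cup Z)$ dominates $Y\cup Z$. It also dominates $C$, since all heads of arcs of $C$ are in $Z$. As $C$ is outermost, $B=C$, so $Y\subseteq Z$. Thus $e\in C$ or $x\in Z$, and one of the two new calls is again of the required kind. It follows that $C$ is listed.

To find an augmenting path, search backward from $T$ in the residual graph, query each vertex reached, and stop at the first source. To find $e$, take a simple path of the flow from $S$ to $T$. It enters $Y$ once and never leaves. Examine its vertices starting at $T$, and from each do a backward residual search that skips the vertices visited by earlier failed searches. The first vertex whose search finds a source is $x$. Each call receives at most $r+2$ positive answers and examines each queried vertex $O(k)$ times.
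\end{proof}

Taking $H=G$ and $S=\{s\}$ shows that $|I(v)|\le4^k$.

\section{Finding Small Dominator Sets}
\label{sec:small}

Algorithm OD computes the families $I(v)$ in $k$ stages. It keeps a sorted list $L(w)\subseteq I(w)$ for each vertex $w$. Stage $j$ completes the lists with the sets of size $j$, processing the vertices in random order. We denote by $R$ the set of vertices already processed in the current stage.

A set $F$ \emph{covers} $w$ if it contains a member of $L(w)$. This can be checked in $2^{O(k)}$ time if $|F|\le k$, and it implies that $F$ dominates $w$. Lemma \ref{lem:outer}(a) gives a partial converse during stage $j$:
\begin{quote}
$(*)$\quad An outermost set $F$ that dominates $w$ covers $w$, provided that $|F|<j$, or $|F|=j$ and $w\in R$.
\end{quote}

To find a set $C\in I(v)$, we search backward from $v$ and treat the vertices of $R$ as sources. The search is short because $R$ is random. It can be misled only by a vertex $u\in R$ that $C$ dominates, and then $L(u)$ reveals part of $C$. We delete this part, together with everything it dominates, and start again. The earlier stages tell us what to delete. This process yields a few candidates, which a second procedure then checks.

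\algbox{Algorithm OD: Find Outermost Dominator Sets}{
\begin{description}\setlength{\itemsep}{2pt}
\item[Initialization:] Make all lists $L(w)$ empty.
\item[Main Loop:] For $j=1,\dots,k$, give the vertices independent priorities, uniform in $[0,1]$, and set $R\leftarrow\emptyset$. For each $v\ne s$, in increasing order of priority, call $\Guess(\emptyset)$ to generate the candidates for $v$, add the accepted ones to $L(v)$, and add $v$ to $R$.
\item[procedure $\Guess(F)$:] If $|F|=j$, make $F$ a candidate and return. If $|F|>j$ or $F$ covers $v$, return. Otherwise let $H$ be $G$ without the arcs of $F$ and the vertices covered by $F$. Apply Lemma \ref{lem:enum} to $H$ and $v$, with $r=j-|F|$ and with sources $s$ and the vertices of $R$ in $H$. For each listed set $F'$ of size $r$, make $F\cup F'$ a candidate. For each queried vertex $u\in R$ and each $B\in L(u)$, call $\Guess(F\cup B)$.
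\item[procedure $\Test(C,w)$:] Do a depth-first search backward from $w$ in $G-C$. On reaching a vertex covered by $C$, retreat. On reaching $s$ or an uncovered vertex of $R$, stop; the answer is \textbf{false}. \emph{Scan} any other vertex reached, by searching its entering arcs. If the search finishes, the answer is \textbf{true}.

If the search met a vertex whose list contains $C$ itself, add $C$ to the list of each scanned vertex that cannot be reached, along examined arcs, from the vertex where the search stopped. (If the answer is \textbf{true}, this means every scanned vertex.)
\item[Acceptance:] A \emph{rival} of a candidate $C$ is a set $B\ne C$, either a candidate or a member of $L(v)$ of size less than $j$, such that $\Test(B,v)$ is true and at least $|B|$ arcs $(x,y)$ of $C$ either are in $B$ or have $\Test(B,x)$ true. Run all the tests that occur in this definition, and $\Test(C,v)$ for each candidate $C$. Accept $C$ if $\Test(C,v)$ is true and $C$ has no rival.
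\end{description}}

The graph $H$ is never built; we check vertices for being covered as we meet them. In the next three lemmas we assume that $v$ is being processed in stage $j$ and that all earlier steps were correct.

\begin{lemma}
\label{lem:guess}
Every $C\in I(v)$ of size $j$ becomes a candidate.
\end{lemma}
\begin{proof}
We show by downward induction on $|F|$ that a call $\Guess(F)$ with $F\subseteq C$ makes $C$ a candidate. This is clear if $F=C$. Otherwise $F$ is outermost and does not dominate $v$. By $(*)$, the vertices deleted to form $H$ are exactly those of $D(F)$. Let $U$ be the set of vertices of $R$ queried by the algorithm of Lemma \ref{lem:enum}.

Suppose $C$ dominates some $u\in U$. By $(*)$, $L(u)$ contains a set $B\subseteq C$. Since $u$ is in $H$, $B\not\subseteq F$. The induction hypothesis applies to the call $\Guess(F\cup B)$.

Suppose $C$ dominates no vertex of $U$. The algorithm of Lemma \ref{lem:enum} would run in the same way with source set $S=\{s\}\cup U$. It suffices to show that $C-F$ is an outermost minimal dominator set of $v$ in $H$ with respect to $S$. It dominates $v$, because every vertex of $S$ is reachable from $s$ in $G-C$ and $v$ is not. Every path from $s$ in $G-F$ lies in $H$. Hence each arc of $C-F$ is the only arc of $C$ on some path from $s$ to $v$ in $H$, which proves minimality. For the same reason, if $B$ dominates $C-F$ in $H$, then $F\cup B$ dominates $C$ in $G$. If also $|B|\le|C-F|$, then $F\cup B=C$, so $B=C-F$.
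\end{proof}

\begin{lemma}
\label{lem:test}
Let $|C|\le j$. If $\Test(C,w)$ is true, then $C$ dominates $w$. The converse holds if $C$ is outermost. If the test meets a vertex whose list contains $C$, then it adds $C$ to the lists of exactly those scanned vertices $x$ that are in $D(C)$, and $C\in I(x)$ for each of them.
\end{lemma}
\begin{proof}
If the search finishes, every path from $s$ to $w$ in $G-C$ would contain a covered vertex, so there is no such path. Suppose $C$ is outermost and the search stops at $y$. By $(*)$, $y\notin D(C)$. Hence no vertex reachable from $y$ in $G-C$ is in $D(C)$; in particular $w\notin D(C)$.

If $C$ occurs in a list, it is outermost. Let $Q$ be the set of scanned vertices not reachable from $y$ along examined arcs, or of all scanned vertices if the search finishes. We have just seen that the other scanned vertices are not in $D(C)$. No vertex of $Q$ is on the search stack at the end. Thus every arc of $G-C$ into a vertex of $Q$ was examined, and it comes from $Q$ or from a covered vertex. It follows that $Q\subseteq D(C)$. For $x\in Q$, the set $C$ contains a member of $I(x)$. This member has size $j$, since $x$ was not covered, so it equals $C$.
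\end{proof}

\begin{lemma}
\label{lem:accept}
A candidate is accepted if and only if it is in $I(v)$.
\end{lemma}
\begin{proof}
Let $C\in I(v)$ be a candidate. Then $\Test(C,v)$ is true. A rival $B$ would dominate a subset $C'$ of $C$ with $|C'|\ge|B|$. Since $C'$ is outermost, $B=C'$. Since $B$ dominates $v$ and $C$ is minimal, $B=C$, a contradiction.

Let $C\notin I(v)$ be a candidate with $\Test(C,v)$ true, and let $C'\subseteq C$ be a minimal dominator set of $v$. By Lemma \ref{lem:outer}(b), some $B\in I(v)$ with $|B|\le|C'|$ dominates $C'$. If $|B|<j$ then $B\in L(v)$, and otherwise $B$ is a candidate by Lemma \ref{lem:guess}. The tests on $B$ are exact by Lemma \ref{lem:test}. Thus $B$ is a rival of $C$.
\end{proof}

\begin{theorem}
\label{thm:OD}
Algorithm OD computes $I(v)$ for every $v\neq s$. Consequently, in a flow graph with $n$ vertices and $m$ arcs, all the values $\min\{\kappa(v),k+1\}$, and a minimum dominator set of every $v$ with $\kappa(v)\le k$, can be found in $2^{O(k^2)}m\log n$ expected time.
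\end{theorem}
\begin{proof}
Correctness follows by induction from Lemmas \ref{lem:guess}, \ref{lem:test}, and \ref{lem:accept}.

To bound the time, fix a stage $j$ and a vertex $v$, and condition on the priority $p$ of $v$. Each vertex other than $s$ and $v$ is then in $R$ independently with probability $p$. A call of $\Guess$ makes $2^{O(k)}$ recursive calls, each with a strictly larger set. Thus the numbers of calls, of candidates, and of positive answers to queries are all $2^{O(k^2)}$.

These calls depend on $R$ only through the queries. Indeed, covering by a set of size less than $j$ involves only earlier stages, and for $u\in R$ the list $L(u)$ consists of all members of $I(u)$ of size at most $j$. Each query of a new vertex other than $s$ and $v$ is positive with probability $p$. The number $M$ of distinct vertices queried therefore has expectation at most $2^{O(k^2)}/p$. The calls take $2^{O(k^2)}(M+1)$ time.

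Now condition also on the answers to these queries. This fixes the $2^{O(k^2)}$ tests to be run, and the unqueried vertices are still in $R$ independently with probability $p$. For a call $\Test(C,w)$ we define two sequences of vertices that do not depend on the priorities. The first, $\sigma_1$, lists the uncovered vertices in the order the search would reach them if $R$ were empty and the lists held only their sets of size less than $j$. The second, $\sigma_2$, is the order of a backward depth-first search from $w$ in $G-C$ with the vertices of $D(C)$ deleted; it is empty if $w\in D(C)$.

If the test meets no vertex whose list contains $C$, the scanned vertices form a prefix of $\sigma_1$. Otherwise $C$ is outermost, and by Lemma \ref{lem:test} every scanned vertex in $D(C)$ gains a list entry. A search that enters $D(C)$ stays inside it until it retreats, and it does not stop there. Thus the remaining scanned vertices form a prefix of $\sigma_2$. Neither prefix contains a vertex of $R$. The longest such prefix of a fixed sequence has expected length $O(M+1/p)$, and length at most $n$.

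A test takes $2^{O(k)}$ time, plus $2^{O(k)}$ per scanned vertex. At most $4^kn$ list entries are ever made, so the scans that produce entries take $2^{O(k)}n$ time in all. The rest of the work for $v$ takes $2^{O(k^2)}\min\{n,1/p\}$ expected time. Since $\int_0^1\min\{n,1/p\}\,dp=1+\ln n$, the total over all vertices and stages is $2^{O(k^2)}n\log n$. The number of vertices after the transformation is linear in the original number of arcs, which gives the stated bound.
\end{proof}

\section{Finding the Sizes of Large Dominator Sets}
\label{sec:large}

The families $I(v)$ can have size exponential in $k$, so for larger $k$ we compute only $\lambda(v)$. Cheung, Lau, and Leung \cite{CLL} reduce this to solving a random linear system, which is triangular if the graph is acyclic. We replace $G$ by a larger graph whose system is also easy to solve. Its connectivities are those of $G$ times a scale factor, up to an error that rounding removes.

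The construction combines two known devices: unrolling a cyclic network in time \cite{ACLY}, and attaching a star to each component in a hierarchy of well-connected arc sets \cite{BBLST}. We begin with the hierarchy. Let $b=k+1$ and $h=\lfloor\log m\rfloor+1$.

A \emph{hierarchy} gives each arc a level in $\{0,\dots,h-1\}$. A \emph{cluster} of level $i$ is a strongly connected component of the subgraph formed by the arcs of level at most $i$. We regard clusters of different levels as distinct. If two clusters meet, the one of lower level is contained in the other. A cluster $K$ of level $i$ \emph{owns} the arcs of level $i$ with both ends in $K$; we denote the set of these by $A_K$. For an arc set $E$ and a vertex set $X$, let
\[
\Split(E,X)=\min\bigl\{\,|\{(u,w)\in E: w\in X\}|,\ |\{(u,w)\in E: u\notin X\}|\,\bigr\},
\]
and let $\Cost(X)=\sum_K\Split(A_K,X)$.

We use the strong low-diameter decomposition of Bringmann, Cassis, and Fischer \cite{BCF}, in the following form. There is a $\gamma=O(\log^3m)$ such that, given polynomially bounded positive integer arc lengths $\ell$ and a polynomially bounded $\Delta$, one can find in $O(m\log^3m)$ expected time an arc set $S$ with two properties. Its expected size is at most $\gamma\,\ell(A)/\Delta$, and every strongly connected component of $G-S$ has diameter at most $\Delta$ in $G-S$. By repeating the computation we can ensure that $|S|\le2\gamma\,\ell(A)/\Delta$. We combine this with the familiar method of multiplying the lengths of heavily used arcs \cite{GK}.

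\begin{lemma}
\label{lem:hier}
There are an integer $q=(k\log m)^{O(1)}$ and an algorithm that builds a random hierarchy in $m(k\log m)^{O(1)}$ expected time, such that each fixed set $X$ with $|\partial X|\le b$ has $\Cost(X)\le q$ with probability at least $1/2$.
\end{lemma}
\begin{proof}
We construct arc sets $B_0=A,B_1,\dots,B_h=\emptyset$ with $|B_{i+1}|\le|B_i|/2$. The level of an arc is the largest $i$ such that it is in $B_i$. Let
\[
\Delta=8\gamma m,\qquad \tau=2hb(\lfloor\log\Delta\rfloor+1),\qquad t=16\gamma\tau .
\]

Given $B_i\ne\emptyset$, set all lengths to one and do $\tau$ rounds. In each round, compute a decomposition $S$ for the current lengths. In each strongly connected component $Q$ of $G-S$, choose a root and find shortest-path trees out of it and into it. Let $B_i[Q]$ be the set of arcs of $B_i$ with both ends in $Q$. For each $(u,w)\in B_i[Q]$, select the tree path from the root to $w$ and the tree path from $u$ to the root. Double the length of every arc that lies on at least $t$ selected paths. The counts are subtree sums, so they take linear time. After all the rounds, let $B_{i+1}$ be the set $S$ of a round chosen uniformly at random.

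The selected paths of a round have total length at most $2|B_i|\Delta$, so the round increases $\ell(A)$ by at most $2|B_i|\Delta/t$. Thus $\ell(A)\le m+m|B_i|\le2m|B_i|$ throughout, and every $S$ has size at most $|B_i|/2$.

Call a round \emph{bad} if $\Split(B_i[Q],X)\ge bt$ for some component $Q$. In a bad round at least $bt$ selected paths enter $X$: paths from the root of $Q$ if the root is outside $X$, and paths to the root otherwise. Hence some arc of $\partial X$ is doubled. An arc is doubled only when its length is at most $\Delta$. There are therefore at most $b(\lfloor\log\Delta\rfloor+1)=\tau/(2h)$ bad rounds. With probability at least $1/2$, no level chooses a bad round.

Assume this is so. Each cluster of level $i$ lies within one component $Q$ of $G-B_{i+1}$ and owns only arcs of $B_i[Q]$. The clusters of level $i$ within $Q$ contribute at most $\Split(B_i[Q],X)<bt$ to $\Cost(X)$. They contribute nothing unless $Q$ meets both $X$ and its complement. In that case $Q$ contains an arc of $\partial X$, so there are at most $b$ such components. We can take $q=hb^2t$.
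\end{proof}

Let $N=q+1$, let $\rho=2^{\lceil\sqrt{\log n\log N}\rceil}$, and let $c=\lceil\log_\rho n\rceil$. A cluster $K$ that owns an arc has at least two vertices. Its \emph{class} is the integer $j\in\{1,\dots,c\}$ with $\rho^{j-1}<|K|\le\rho^j$.

The \emph{lifted graph} $G'$ has a \emph{copy} $(v,x)$ of each vertex $v$ for each vector $x\in\{0,\dots,N-1\}^c$. For each cluster $K$ of class $j$ and each value of $(x_{j+1},\dots,x_c)$, it also has a \emph{hub} $(K,x_{j+1},\dots,x_c)$ of class $j$. Each arc $(u,w)$ of $G$ has one copy for each $x$, defined as follows.
\begin{itemize}
\item If $(u,w)$ has no owner, the copy is an arc from $(u,x)$ to $(w,x)$.
\item If its owner $K$ has class $j$, let $x'$ be $x$ with coordinate $j$ increased by one modulo $N$. If $x_j<N-1$, the copy is an arc from $(u,x)$ to $(w,x')$. If $x_j=N-1$, the copy consists of two new arcs, from $(u,x)$ to the hub $(K,x_{j+1},\dots,x_c)$ and from this hub to $(w,x')$.
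\end{itemize}
We merge the copies of $s$ into one vertex $s'$, which has $\Lambda=bN^c$ outgoing arcs. Let $\lambda'(v)$ be the maximum number of arc-disjoint paths from $s'$ to the set of copies of $v$.

The next two lemmas show that $G'$ nearly preserves connectivity and that its cycles can be broken by deleting few hubs at a time.

\begin{lemma}
\label{lem:lift}
If $v\in X$ and $s\notin X$, then $N^c\lambda(v)\le\lambda'(v)\le N^c|\partial X|+N^{c-1}\Cost(X)$.
\end{lemma}
\begin{proof}
The copies of an arc induce a permutation of the vectors $x$. Thus a path in $G$ lifts to $N^c$ arc-disjoint walks in $G'$, and arc-disjoint paths have arc-disjoint lifts. This proves the first inequality.

For the second, let $X'$ consist of all copies of vertices of $X$, together with all hubs of each cluster $K$ such that $A_K$ has fewer tails outside $X$ than heads inside $X$. At most $N^c|\partial X|$ arcs that avoid hubs enter $X'$. Each owned arc has $N^{c-1}$ copies that pass through hubs. Hence exactly $N^{c-1}\Split(A_K,X)$ arcs incident to hubs of $K$ enter $X'$.
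\end{proof}

\begin{lemma}
\label{lem:cycles}
Every closed walk in $G'$ contains a hub. A closed walk with no hub of class greater than $j$ contains at most $\rho h$ distinct hubs of class $j$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a closed walk with no hub of class greater than $j$, where $j\ge0$. Project it to a closed walk in $G$ as follows. Replace each arc that avoids hubs by its original. If $\Gamma$ passes through a hub of $K$, entering along a copy of $(u,w)$ and leaving to a copy of $w'$, use $(u,w)$ followed by a path from $w$ to $w'$ whose arcs have level at most that of $K$.

Let $i$ be the highest level on the projection. The projection lies within one cluster $K^*$ of level $i$, and $K^*$ contains the owner of every owned arc on the projection. Moreover, $\Gamma$ uses all or part of a copy of an arc of level $i$, and $K^*$ owns this arc. Let $j^*\geq 1$ be the class of $K^*$.

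Suppose $j^*>j$. Passing through a hub of class at most $j$ preserves coordinate $j^*$, and no arc that avoids hubs decreases it. The copy of the arc owned by $K^*$ avoids hubs, so it increases this coordinate. This is impossible on a closed walk. Thus $j^*\le j$, and in particular $j\ne0$.

All the owners involved now have class at most $j$, so coordinates $j+1,\dots,c$ are constant along $\Gamma$. Distinct hubs of class $j$ on $\Gamma$ therefore belong to distinct clusters. Each of these has more than $\rho^{j-1}$ vertices and lies in $K^*$, which has at most $\rho^j$. There are fewer than $\rho$ of them at each level.
\end{proof}

\begin{lemma}
\label{lem:solve}
With high probability, all the values $\lambda'(v)$ can be computed in $m(\rho h\Lambda)^{O(1)}$ time.
\end{lemma}
\begin{proof}
Split each hub of class $j$ into an entry vertex and an exit vertex, joined by $\Lambda$ parallel \emph{hub arcs} of class $j$. Since $\lambda'(v)\le\Lambda$, this changes none of the values. Let $W$ be the matrix, indexed by the arcs of the resulting graph, that has a distinct indeterminate in position $(e,f)$ if the head of $e$ is the tail of $f$, and zero elsewhere. Its order and its number of nonzeros are at most $\mu=O(mN^c\Lambda)$, which is polynomial in $m$. Let $J$ be the identity matrix minus $W$.

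We recall the argument of \cite{CLL}. Let $W_v$ be the submatrix of $J^{-1}$ whose rows are the arcs leaving $s'$ and whose columns are the arcs entering copies of $v$. Then $W_v$ has rank $\lambda'(v)$. To see this, expand each entry as a formal sum over walks. Splitting each walk at its first arc in a fixed minimum cut factors $W_v$ through a space of dimension $\lambda'(v)$. Conversely, substituting one for consecutive arcs on $\lambda'(v)$ arc-disjoint paths, and zero elsewhere, produces an identity submatrix of that order.

Each minor of $J^{-1}$ is, up to sign, a minor of $J$ divided by $\det J$. Substitute random elements of a sufficiently large finite field of polynomial size for the indeterminates. By the Schwartz--Zippel lemma, with high probability every $W_v$ keeps its rank. The polynomially many principal minors of $J$ used below also stay nonzero, since each has constant term one.

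It remains to compute $\Lambda$ rows of $J^{-1}$. Let $z=\rho h\Lambda$. Let $Q$ be a set of arcs with no hub arc of class greater than $j$, and let $\mu_Q$ be the number of nonzeros in the principal submatrix $J_Q$. We claim that, after preprocessing, a linear system with matrix $J_Q$ can be solved in $O(2^jz\mu_Q)$ time.

Block substitution reduces the system to one system for each strongly connected component of the directed graph of $J_Q$. If $j=0$, these components are single elements by Lemma \ref{lem:cycles}. Otherwise the same lemma shows that in each component the set $Z$ of hub arcs of class $j$ has size at most $z$. The induction hypothesis applies to the rest of the component. We precompute the inverse of the $|Z|\times|Z|$ Schur complement, using $|Z|$ solutions on the rest and $O(|Z|^3)$ further operations. Block elimination then solves a system on the component with two solutions on the rest, a constant number of sparse products, and one product with the stored inverse. The claim follows.

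The preprocessing and the $\Lambda$ solutions take $O(2^cz^2\mu)$ time in all, and $2^c\le\Lambda$. Each $W_v$ has $\Lambda$ rows and $O(\Lambda)$ columns, so its rank takes $O(\Lambda^3)$ time to compute.
\end{proof}

\algbox{Algorithm LD: Find the Sizes of Dominator Sets by Lifting}{
\begin{description}\setlength{\itemsep}{2pt}
\item[Main Loop:] Repeat $\Theta(\log m)$ times, independently: build a hierarchy by Lemma \ref{lem:hier}, form its lifted graph, and compute $\lambda'(v)$ for every $v\ne s$ by Lemma \ref{lem:solve}.
\item[Output:] For each $v$, report the least value of $\lfloor\lambda'(v)/N^c\rfloor$ obtained.
\end{description}}

\begin{theorem}
\label{thm:LD}
With high probability, Algorithm LD reports $\lambda(v)$ for every $v\neq s$. Consequently, in a flow graph with $m$ arcs, all the values $\min\{\kappa(v),k+1\}$ can be found with high probability in expected time $m\cdot2^{O(\sqrt{\log m\log(k\log m)})}$.
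\end{theorem}
\begin{proof}
With high probability all the values $\lambda'(v)$ are computed correctly. By Lemma \ref{lem:lift}, no estimate is then below $\lambda(v)$. For each $v$, fix a set $X$ with $v\in X$, $s\notin X$, and $|\partial X|=\lambda(v)\le b$. In each iteration $\Cost(X)<N$ with probability at least $1/2$. When this happens, $\lambda'(v)<N^c(\lambda(v)+1)$ and the estimate is exact. A union bound over $v$ proves correctness.

The expected time is $m(\rho N^ck\log m)^{O(1)}$. We have $N^c\le N\cdot2^{\sqrt{\log n\log N}}$ and $\log N=O(\log(k\log m))=O(\log m)$. This gives the stated bound, which also absorbs the factor of $k$ lost in the transformation of Section \ref{sec:outer}.
\end{proof}

We close the section with evidence that $k=m^{o(1)}$ is the whole range in which almost-linear time is possible. The reduction follows the pattern of known lower bounds for multi-terminal flows \cite{KT}. The \emph{orthogonal vectors} problem asks whether two sets of $r$ zero-one vectors, of dimension polylogarithmic in $r$, contain an orthogonal pair, one vector from each set. An algorithm for it with running time $O(r^{2-\varepsilon})$ would refute the strong exponential time hypothesis \cite{Williams}.

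\begin{theorem}
\label{thm:lower}
Fix $0<\delta\le1$. If the values $\min\{\kappa(v),k+1\}$ for $k=\lfloor m^\delta\rfloor$ can be computed in $m^{1+o(1)}$ time when ineligible vertices are allowed, then orthogonal vectors can be solved in $r^{2-\delta+o(1)}$ time.
\end{theorem}
\begin{proof}
Divide the first set into $O(r^{1-\delta})$ groups of size at most $r^\delta$. For each group, build a graph with an arc from $s$ to each vector $a$ of the group, an arc from $a$ to coordinate $i$ if $a_i=1$, and an arc from $i$ to each vector $y$ of the second set with $y_i=1$. Only the vectors of the group are eligible. If some $y$ is unreachable, there is an orthogonal pair. Otherwise delete the unreachable coordinates. Then $r\le m\le r^{1+o(1)}$, and $\kappa(y)\le k$ is the number of vectors of the group that are not orthogonal to $y$. Compare it with the size of the group.
\end{proof}

\section{Remarks}
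\label{sec:remarks}

Our algorithms extend the reach of dominator computations from one vertex to $k$, but they do not replace the algorithm of \cite{FGMT} when $k=1$. That algorithm is deterministic, saves a logarithmic factor, and finds the dominator nearest to each vertex. Algorithm OD finds the minimum dominator set nearest to $s$. We have not been able to find, in near-linear time for general fixed $k$, the minimum dominator set nearest to each vertex. Nor do we obtain the edge-connected components studied in \cite{GIK,GKKPP}.

Algorithm LD gives only the sizes of the sets, and for $k=m^\delta$ it takes $m^{1+O(\sqrt\delta)}$ time. The loss comes from the need for a separate coordinate for each class of clusters. Whether $k^{O(1)}m^{1+o(1)}$ time is achievable, as it is for acyclic graphs, remains open. So does the existence of a deterministic linear-time algorithm for each fixed $k$.

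\end{document}
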